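# Adaptive Gaussianization for robust variable selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sharpest results on high-dimensional regression assume Gaussian errors. Their heavy-tailed counterparts have been derived one procedure at a time, usually with a loss of efficiency. We show that for Gaussian designs a single preprocessing step suffices. The design covariance is unknown, and the errors, independent of the design, may follow any unknown distribution $F$, with no condition on moments, symmetry or smoothness. A polynomial-time randomized transformation brings the sample within $o(1)$ in total variation of a Gaussian linear model. This model has the same coefficients, the same design law, $(1-o(1))n$ observations and error variance $1/I(F)+o(1)$, where $I(F)$ is the Fisher information. For $s$-sparse coefficients and well-conditioned covariance, the transformation works when $s\log(ep/s)=o(n)$, and we prove that this condition is sharp. We deduce that the exact signal threshold for support recovery with uncorrelated covariates is $(\sqrt{2\log p}+\sqrt{2\log s})/\sqrt{nI(F)}$, and that it is attained without knowing $F$. With correlated covariates we obtain a fully efficient oracle property whenever $s\log p=o(n)$. For smooth densities and $s\log(ep/s)=o(\sqrt n)$, the reduction can be reversed, which gives asymptotic equivalence in the sense of Le Cam.

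## 1. Introduction

In genomics, finance and many other fields, a few relevant covariates must be found among far more candidates than there are observations, and the errors are often far from normal. The most precise theory for this task is nevertheless Gaussian. Examples are exact thresholds for support recovery [Butucea et al. (2018), Ndaoud and Tsybakov (2020)] and sharp minimax constants [Su and Candès (2016)]. A basic question of robust statistics is how much of this theory survives when the error distribution is unknown and heavy-tailed.

The usual approach changes the loss function. Belloni and Chernozhukov (2011) obtained rates for $L_1$-penalized quantile regression. Fan, Fan and Barut (2014) proved that a reweighted version, the adaptive robust Lasso, has the oracle property of Fan and Li (2001) even under Cauchy errors. They need signals of order at least $\sqrt{s(\log p)/n}$, and their normal approximation needs $s=o(n^{1/8})$. Tan, Wang and Zhou (2022) lowered the signal requirement to order $\sqrt{(\log p)/n}$ by smoothing the loss. These estimators have the variance of quantile regression, which generally exceeds the information bound. Composite quantile and rank losses narrow the gap [Zou and Yuan (2008), Bradic, Fan and Wang (2011), Wang et al. (2020)]. In fixed dimension the gap can be closed by estimating the score function [Bickel (1982)]. For sparse models, Chae, Lin and Dunson (2019) studied a Bayesian analogue with a regular symmetric error density. Each of these results concerns a particular estimator.

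A second approach changes the data. In nonparametric regression, Grama and Nussbaum (2002) proved that regular errors are asymptotically equivalent to Gaussian errors with the same Fisher information, and Cai and Zhou (2009) produced nearly Gaussian data from local medians. Both rely on smoothness of the regression function. Lou, Bresler and Pananjady (2025a, 2025b) convert one noise law into another, observation by observation, at the price of a larger noise level. Tajdini et al. (2026) convert regression procedures for finite-variance errors into procedures for errors with a moment of order between one and two. We know of no earlier reduction for sparse regression that holds in total variation and preserves the Fisher information.

In this paper, we construct such a reduction and call it adaptive Gaussianization. It applies an estimated score function to the residuals of an initial fit, rescales them, and rotates the sample at random. The output is asymptotically indistinguishable from a Gaussian linear model with error variance at most $1/I(F)+o(1)$. Hence every Gaussian-model guarantee that holds uniformly in the noise level transfers to arbitrary errors, with its constants unchanged. This covers error bounds, selection probabilities, coverage, size, power and false discovery rates. The initial fit need only be consistent, at an arbitrarily slow rate.

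We assume that the covariates are Gaussian and independent of the errors. This is the usual setting for sharp selection thresholds, and it is the setting of the simulations of Fan, Fan and Barut (2014). Their theorems allow fixed designs and are not special cases of ours. Some such restriction is unavoidable, since we show that no reduction of this kind exists for a fixed orthogonal design.

Several ingredients have precedents. Transformed residuals are the classical pseudo-observations [Huber (1981)], and Perry et al. (2018) used an entrywise score transformation in spiked matrix models. Our criterion for estimating the score is due to Cox (1985) and Hyvärinen (2005); see Feng et al. (2024) for its use in regression. That a nonlinearity acts like extra noise under a Gaussian design goes back to Brillinger (1982), and was made precise for the Lasso risk by Thrampoulidis, Abbasi and Hassibi (2015). Random rotations appear in the reductions of Brennan, Bresler and Huleihel (2018). The new step is a coupling with an exactly Gaussian sample whose total, unnormalized Euclidean error tends to zero.

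Section 2 defines the transformation, and Section 3 gives the fixed-design counterexample. Section 4 establishes the reduction, its exact range of validity and the asymptotic equivalence. Section 5 derives the selection threshold and the oracle property. All proofs are in Section 6.

## 2. Adaptive Gaussianization

We observe
$$y=X\beta^*+\varepsilon. \tag{2.1}$$
Except in Section 3, the $n\times p$ matrix $X$ has independent $N(0,\Sigma)$ rows $x_i^T$, and $\varepsilon$ is independent of $X$. The errors need not be centered, so an intercept can be absorbed in them. The quantities $p,\beta^*,\Sigma$ may vary arbitrarily with $n$, which makes our limits uniform over the stated parameter sets.

We write $X_j$ for the $j$th column, $\mathcal M_*=\operatorname{supp}(\beta^*)$, $\|\cdot\|$ for the Euclidean norm and $\|v\|_\Sigma^2=v^T\Sigma v$. Scalar functions act on vectors componentwise. The letter $Z$ denotes a standard normal variable, with density $\phi$ and distribution function $\Phi$. Let $G_N(\beta,\Sigma,\sigma)$ be the law of $N$ observations from (2.1) with coefficient $\beta$ and independent $N(0,\sigma^2)$ errors.

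For a nonzero finite measure $F$ on $\mathbb R$, define
$$I(F)=\sup_{\psi\in C_c^1}\int(2\psi'-\psi^2)\,dF,\qquad \sigma_F=I(F)^{-1/2}. \tag{2.2}$$
We always have $I(F)\in(0,\infty]$, because $I(F)=0$ would force $F$ to be a multiple of Lebesgue measure. A probability distribution has $I(F)<\infty$ exactly when it has an absolutely continuous density $f$ whose score $\psi_f=-f'/f$ lies in $L_2(F)$. In that case $I(F)=\int\psi_f^2\,dF$ [Huber (1981), Chapter 4].

The basic transformation acts on $N$ observations $(X,y)$. Its inputs are an initial vector $\beta^{\rm ini}$, a function $\psi$ and a scale $\kappa>0$. Put
$$g=\psi(y-X\beta^{\rm ini}),\qquad u=g/\|g\|,$$
where the zero vector is assigned an arbitrary fixed direction. Independently draw a Haar-distributed $N\times N$ orthogonal matrix $O$ and a variable $R\ge0$ with $R^2\sim\chi^2_N$. Output
$$\tilde X=OX,\qquad y^\circ=O(X\beta^{\rm ini}+\kappa Ru). \tag{2.3}$$

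To see the idea, let $\delta=\beta^*-\beta^{\rm ini}$. A multiple of $g=\psi(\varepsilon+X\delta)$ behaves like $X\delta$ plus noise, but this noise is neither Gaussian nor independent of $X$. After the rotation, only the lengths of $X\delta$ and $\kappa Ru$ and the angle between them affect the law of the output. These three numbers can be matched with their Gaussian counterparts.

The adaptive procedure learns the inputs from a negligible part of the sample. Fix $h_1,h_2,\ldots\in C_c^1$ with $|h_k|,|h_k'|\le1$, whose span is dense in $C_c^1$ for the norm $\|h\|_\infty+\|h'\|_\infty$. Rescaled cubic B-splines with dyadic knots are one choice. Given integers $m\le n/3$ and $L\ge1$, split the observations at random into sets $D_1,D_2,D_3$ of sizes $m$, $m$ and $N=n-2m$.

*Step 1.* Compute an initial estimate $\hat\beta^{\rm ini}$ from $D_1$.

*Step 2.* Write $\mathbb P_2h=m^{-1}\sum_{i\in D_2}h(y_i-x_i^T\hat\beta^{\rm ini})$. Let $\hat\psi$ maximize $\mathbb P_2(2\psi'-\psi^2)$ over
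$$\Psi_L=\Big\{\sum_{k\le L}\theta_kh_k:\|\theta\|_1\le L\Big\}.$$
Put $\tilde\psi=\hat\psi+1/L$ if $\mathbb P_2\hat\psi\ge0$, and $\tilde\psi=\hat\psi-1/L$ otherwise. Set
$$\hat a=\mathbb P_2\tilde\psi',\qquad \hat b=\mathbb P_2\tilde\psi^2,\qquad \hat\kappa=\hat b^{1/2}/\hat a,\qquad \hat\sigma^2=\hat\kappa^2+L^{-2}, \tag{2.4}$$
with $\hat\kappa=1$ if $\hat a\le0$.

*Step 3.* Apply (2.3) to $D_3$ with inputs $(\hat\beta^{\rm ini},\tilde\psi,\hat\kappa)$. Return $\tilde X$ and $\tilde y=y^\circ+\xi/L$, where $\xi\sim N(0,\mathbf I_N)$ is drawn independently.

Step 2 is a convex quadratic program in $L$ variables. Step 3 takes $O(n^3+n^2p)$ arithmetic operations. Neither uses $F$ or $\Sigma$.

## 3. Impossibility under a fixed design

One might hope to Gaussianize the errors while keeping the design fixed. This fails even for an orthogonal design, a single signal and a known error law. Let $n=p$ run through the powers of two, and let $X$ be a Hadamard matrix, so that $x_{ij}=\pm1$ and $X^TX=n\mathbf I_n$. Let $P_\beta$ be the law of $y$ under independent standard Cauchy errors.

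**Proposition 1.** *For every $\sigma>0$,*
$$\liminf_{n\to\infty}\ \inf_K\ \sup_{\|\beta\|_0\le1}{\rm TV}\big(KP_\beta,\,N(X\beta,\sigma^2\mathbf I_n)\big)>0,$$
*where the infimum is over all Markov kernels.*

Thus no constant inflation of the variance is enough. The results below depend on replacing the design by another one with the same law.

## 4. Reduction to Gaussian errors

Our only requirement on the errors is that their empirical distribution has a nonzero limit.

**Condition 1.** There is a fixed nonzero measure $F$ such that $n^{-1}\sum_ih(\varepsilon_i)\to\int h\,dF$ in probability for every continuous $h$ with compact support.

This holds for i.i.d. errors from any distribution, including discrete ones, and for every stationary ergodic sequence. It also allows deterministic or nonidentically distributed errors. Since $F$ may have mass less than one, a constant fraction of the errors may tend to infinity.

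### 4.1. Transformation with nonrandom inputs

We begin with a finite-sample statement that holds for each error vector.

**Theorem 1.** *Let $N\ge2$, and let $\varepsilon\in\mathbb R^N$, $\beta^{\rm ini}$, $\psi$ and $\kappa$ be nonrandom. Suppose that $\psi$ is continuously differentiable with $|\psi'|\le K$. Put*
$$r=\|\beta^*-\beta^{\rm ini}\|_\Sigma,\qquad a=\frac1N\sum_iE\psi'(\varepsilon_i+rZ),\qquad b=\frac1N\sum_iE\psi^2(\varepsilon_i+rZ).$$
*Assume $b>0$ and $\kappa>r$, and let $\sigma^2=\kappa^2-r^2$. Then the output of (2.3) can be written as*
$$y^\circ=\tilde X\beta^*+\sigma z+\Delta,$$
*where $\tilde X$ has independent $N(0,\Sigma)$ rows, $z\sim N(0,\mathbf I_N)$ is independent of $\tilde X$, and, for a universal constant $C$,*
$$E\|\Delta\|\le\frac{C\kappa^2}{\sigma}\left\{\frac{rK}{\sqrt b}+r\sqrt N\,\Big|\frac1\kappa-\frac a{\sqrt b}\Big|+\frac1{\sqrt N}\right\}. \tag{4.1}$$

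The norm in (4.1) is not divided by $\sqrt N$. Linearizing $\psi(\varepsilon+X\delta)$ as $\psi(\varepsilon)+aX\delta$ leaves a remainder of norm about $r\sqrt N$. With the right $\kappa$, the coupling reduces this to order $r+N^{-1/2}$. The bound does not involve $p$ or the conditioning of $\Sigma$.

### 4.2. The adaptive transformation

Let $r_n=\|\hat\beta^{\rm ini}-\beta^*\|_\Sigma$.

**Condition 2.** We have $m/n\to0$, $L\to\infty$ and $L^8(r_n\sqrt{n/m}+m^{-1/2})\to0$ in probability.

If the initial estimator is consistent when given any fixed fraction of the sample, then Condition 2 holds once $n/m$ and $L$ diverge slowly enough. We have not optimized the power of $L$.

Let $\mathcal G$ be the $\sigma$-field generated by $\varepsilon$, the partition and Steps 1 and 2. Define $\sigma_n^2=(\hat\sigma^2-r_n^2)_+$. The following is our main result.

**Theorem 2.** *Under Conditions 1 and 2,*
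$${\rm TV}\big(\mathcal L(\tilde X,\tilde y\mid\mathcal G),\ G_N(\beta^*,\Sigma,\sigma_n)\big)\to0\quad\text{in probability.}$$
*Moreover, $\sigma_n/\hat\sigma\to1$ in probability and $\hat\sigma\le\sigma_F+o_P(1)$. If the errors are i.i.d. with law $F$, then $\hat\sigma\to\sigma_F$ in probability.*

In particular, for each fixed $\sigma_0>\sigma_F$, and uniformly over measurable sets $A$,
$$P\{(\tilde X,\tilde y)\in A\}\le\sup_{0<\sigma\le\sigma_0}G_N(\beta^*,\Sigma,\sigma)(A)+o(1). \tag{4.2}$$
The same holds for expectations of bounded losses. No stability is required of the procedure applied to $(\tilde X,\tilde y)$. The noise level is known only up to a factor $1+o_P(1)$, and we do not claim uniformity in $F$.

By the Cauchy–Schwarz inequality, $\sigma_F^2$ is at most the variance of $F$ and at most the variance factor of quantile regression at any level. For standard Cauchy errors, $\sigma_F^2=2$, against $\pi^2/4$ for the median. For $\sqrt2\,t_4$ errors, $\sigma_F^2=2.8$, against $32/9$ for the median and $4$ for least squares. For uniform or discrete errors, $\sigma_F=0$.

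Sparsity enters only through the initial estimate.

**Condition 3.** We have $p\to\infty$, $\|\beta^*\|_0\le s$ with $1\le s\le p$, $\max_j\Sigma_{jj}\le1$ and $\lambda_{\min}(\Sigma)\ge c_0$ for a constant $c_0\in(0,1]$.

With $\ell(t)=\sqrt{1+t^2}$, consider the robust Lasso
$$\hat\beta^{\rm ini}\in\arg\min_\beta\Big\{\frac1m\sum_{i\in D_1}\ell(y_i-x_i^T\beta)+\lambda\|\beta\|_1\Big\}. \tag{4.3}$$

**Proposition 2.** *Assume Condition 1.*

*(a) There is a universal constant $C_1$ with the following property. Suppose that Condition 3 holds, $\lambda\ge C_1\sqrt{\log(ep/s)/m}$ and $\lambda\sqrt s\to0$. Then (4.3) satisfies $P(r_n\le C_2\lambda\sqrt s)\to1$, where $C_2$ depends only on $F$ and $c_0$.*

*(b) Suppose instead that $\|\beta^*\|_\Sigma$ is bounded and $k=\lfloor m/2\rfloor\to\infty$. Let $\mathcal A$ be any estimator such that $G_k(\beta^*,\Sigma,\sigma)\{\|\mathcal A-\beta^*\|_\Sigma>t_n\}\to0$, uniformly over $\sigma$ in bounded subsets of $[1,\infty)$. Then one call to $\mathcal A$ yields an initial estimate with $P(r_n>t_n)\to0$.*

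Part (a) is similar to results of d'Orsi et al. (2021). Part (b) shows that, for bounded signals, even the initial estimate can come from a Gaussian algorithm. It applies to any covariance and any structure on $\beta^*$.

**Corollary 1.** *Assume Conditions 1 and 3 and $\nu_n=s\log(ep/s)/n\to0$. Use (4.3) with*
$$m=\lceil n\nu_n^{1/4}\rceil,\qquad L=\lceil\log(1/\nu_n)\rceil,\qquad \lambda=C_1\sqrt{\log(ep/s)/m}.$$
*Then the conclusions of Theorem 2 hold.*

Indeed, $r_n\sqrt{n/m}=O_P(\nu_n^{1/4})$, and $m^{-1/2}\le\nu_n^{3/8}$ because $\nu_n\ge1/n$. Only an upper bound on the sparsity is used. If $s\log p=O(n^{1-\gamma})$ for some $\gamma>0$, the choices $m=\lceil n/\log n\rceil$, $L=\lceil\log n\rceil$ and $\lambda=C_1\sqrt{\log(ep)/m}$ need no knowledge of $s$.

### 4.3. Necessity of the sparsity condition

The variance $1/I(F)$ cannot be lowered, even for one coefficient, by the classical information bound. The next theorem shows that the range of sparsities cannot be enlarged either.

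**Theorem 3.** *Let the errors be i.i.d. with a nonnormal law $F$, where $I(F)<\infty$, and let $\Sigma=\mathbf I_p$. Suppose that $p/s\to\infty$ and $s\log(p/s)\ge cn$ for a constant $c>0$. Let $N/n\to1$ and $\eta_n\to0$. Then there is no sequence of Markov kernels, even depending on $F$, whose output under every $s$-sparse $\beta$ is within $\eta_n$ in total variation of a mixture of the laws $G_N(\beta,\mathbf I_p,\sigma)$, $|\sigma-\sigma_F|\le\eta_n$.*

For such $F$ and $p/s\to\infty$, Gaussianization without loss of information is therefore possible if and only if $s\log(p/s)=o(n)$.

### 4.4. Asymptotic equivalence

For a known smooth density and sparser signals, the reduction can be reversed and no observation need be discarded. Call a density $f$ *regular* if $\sqrt f$ has two weak derivatives in $L_2(\mathbb R)$ and $\int\psi_f^4f<\infty$. Normal, logistic and all Student densities, including the Cauchy, are regular.

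Let $\mathcal E_n(f)$ be the experiment (2.1) with i.i.d. errors of density $f$, indexed by all $(\beta^*,\Sigma)$ satisfying Condition 3. Two sequences of experiments are asymptotically equivalent if Markov kernels map each to the other with total variation error tending to zero, uniformly in the parameter.

**Theorem 4.** *(a) Let $f_1,f_2$ be regular densities with equal Fisher information. If $s\log(ep/s)=o(\sqrt n)$, then $\mathcal E_n(f_1)$ and $\mathcal E_n(f_2)$ are asymptotically equivalent.*

*(b) The standard Cauchy and $N(0,2)$ densities have equal Fisher information. Their experiments are not asymptotically equivalent if $s\le p^{1/3}$ and $s\log p\ge c\sqrt n$ for a constant $c>0$.*

The kernels in (a) use only (4.3), score evaluations, sampling from the target density and reflections. Thus statistical and computational lower bounds transfer as well as upper bounds.

## 5. Model selection after Gaussianization

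Throughout this section, $(\tilde X,\tilde y)$ is computed as in Corollary 1.

### 5.1. The exact signal threshold

Let $\Sigma=\mathbf I_p$ and
$$\omega_n=\frac{\sqrt{2\log p}+\sqrt{2\log s}}{\sqrt n}.$$
Following the debias-and-threshold scheme of Ndaoud and Tsybakov (2020), put $w=\tilde y-\tilde X\hat\beta^{\rm ini}$ and
$$T=\hat\beta^{\rm ini}+\frac{\hat\sigma^2\tilde X^Tw}{\|w\|^2},\qquad \hat{\mathcal M}=\Big\{j:|T_j|>\frac{\hat\sigma^2\sqrt{2\log p}}{\|w\|}\Big\}.$$

**Theorem 5.** *Suppose that $\Sigma=\mathbf I_p$, $p\to\infty$, $1\le s\le p/2$ and $s\log(ep/s)=o(n)$. Fix $\sigma>0$.*

*(a) Assume Condition 1 and $\sigma>\sigma_F$. If $\|\beta^*\|_0\le s$ and $\min_{j\in\mathcal M_*}|\beta_j^*|\ge\sigma\omega_n$, then $P(\hat{\mathcal M}=\mathcal M_*)\to1$.*

*(b) Assume that the errors are i.i.d. with law $F$ and that $\sigma<\sigma_F$. For every sequence of selectors, even one that knows $F$, $s$ and $\sigma$, there are vectors $\beta^*$ with $s$ nonzero entries, all equal to $\sigma\omega_n$, for which the probability of selecting $\mathcal M_*$ tends to zero.*

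The threshold is therefore $\omega_n/\sqrt{I(F)}$ for every $F$ with finite Fisher information. Tails matter only through $I(F)$. To first order, neither ignorance of $F$ nor the restriction to polynomial time has any cost.

### 5.2. Oracle property

For correlated covariates we apply the multi-stage Lasso of Zhang (2013) to the transformed sample. Let $\lambda_*=6\hat\sigma\sqrt{(\log p)/N}$ and $t_*=128\lambda_*/c_0$. Starting from $\beta^{(0)}=0$, compute
$$\beta^{(k)}\in\arg\min_\beta\Big\{\frac{\|\tilde y-\tilde X\beta\|^2}{2N}+\lambda_*\sum_jd_j^{(k)}|\beta_j|\Big\},\qquad d_j^{(k)}=1\{|\beta_j^{(k-1)}|\le t_*\}.$$
Let $\hat\beta$ be the iterate with $k=\lceil\log_4n\rceil+1$. A subscript 1 denotes restriction to $\mathcal M_*$, and $\tilde S$ is the corresponding submatrix of $\tilde X$.

**Theorem 6.** *Assume Conditions 1 and 3, $|\mathcal M_*|=s$ and $s\log p=o(n)$. Suppose that for some fixed $\sigma>\sigma_F$,*
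$$\min_{j\in\mathcal M_*}|\beta_j^*|\ge C_3c_0^{-1}\sigma\sqrt{(\log p)/n},$$
*where $C_3$ is a universal constant. Then:*

*(1) With probability tending to one, $\operatorname{sgn}(\hat\beta)=\operatorname{sgn}(\beta^*)$.*

*(2) With $\tilde\sigma^2=\|\tilde y-\tilde X\hat\beta\|^2/(N-s)$,*
$${\rm TV}\Big(\mathcal L\big\{\tilde\sigma^{-1}(\tilde S^T\tilde S)^{1/2}(\hat\beta_1-\beta_1^*)\big\},\ N(0,\mathbf I_s)\Big)\to0.$$

*(3) If the errors are i.i.d. and $I(F)<\infty$, then for every sequence of unit vectors $c\in\mathbb R^s$,*
$$\sqrt n\,c^T\Sigma_{11}^{1/2}(\hat\beta_1-\beta_1^*)\xrightarrow{\ d\ }N\big(0,1/I(F)\big).$$

The limit in (3) is the Cramér–Rao bound of an oracle that knows both the support and the error distribution. The approximation in (2) concerns the whole $s$-dimensional vector, and $s$ may be almost as large as $n/\log p$.

## 6. Proofs

Constants $C$ may change from line to line. We use Stein's identity $EZh(Z)=Eh'(Z)$ and the Gaussian Poincaré inequality: an $M$-Lipschitz function of a standard normal vector has variance at most $M^2$. We also use ${\rm TV}(N(v,\mathbf I),N(0,\mathbf I))\le\|v\|/2$. Two lemmas are deferred to Section 6.9.

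### 6.1. Proof of Theorem 1

Rescaling $\psi$, we may assume $b=1$. Let $B$ be the expression in braces in (4.1), and put $\rho=r/\kappa$. Since $|a|\le K$, we have $\rho\le B$.

Let $\delta=\beta^*-\beta^{\rm ini}$, $\zeta=X\delta/r$ and $v=\Sigma\delta/r$. Then
$$X=\zeta v^T+X_\perp, \tag{6.1}$$
where $\zeta\sim N(0,\mathbf I_N)$ and $X_\perp$ has i.i.d. centered Gaussian rows independent of $\zeta$. If $r=0$, take $v=0$ and an independent $\zeta$. In both cases $g=\psi(\varepsilon+r\zeta)$.

*Step 1: the angle.* Let $g_0=\psi(\varepsilon)$, with direction $u_0$. Put
$$\bar\zeta=\zeta/\|\zeta\|,\qquad c=\bar\zeta^Tu,\qquad c'=\bar\zeta^Tu_0,\qquad W=\zeta^T(g-g_0)-Nra.$$
Stein's identity gives $EW=0$. Since $|g_i-g_{0i}|\le Kr|\zeta_i|$, we have $EW^2\le3NK^2r^2$. Direct expansion gives
$$\|\zeta\|\|g\|(c-c'-ra)=(\|g_0\|-\|g\|)\,\zeta^Tu_0+W+ra(N-\|\zeta\|\|g\|). \tag{6.2}$$

A nonnegative variable $V$ with $EV^2=N$ satisfies $E(V-\sqrt N)^2\le2\operatorname{Var}V$. By the Poincaré inequality,
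$$E(\|\zeta\|-\sqrt N)^2\le2,\qquad E(\|g\|-\sqrt N)^2\le2K^2r^2. \tag{6.3}$$
It follows that $E\big|N-\|\zeta\|\|g\|\big|\le\sqrt{2N}(1+Kr)$. Also $|ra|=|E\zeta^Tg|/N\le\min(1,Kr)$ and $\big|\|g_0\|-\|g\|\big|\le Kr\|\zeta\|$. Hence the right side of (6.2) has expected absolute value at most $6Kr\sqrt N$.

By (6.3), the event $\|\zeta\|\|g\|<N/4$ has probability at most
$$8/N+\min(1,8K^2r^2/N)\le8/N+3Kr/\sqrt N.$$
On that event we use $|c-c'-ra|\le3$. Therefore $d=c-c'-\rho$ satisfies
$$E|d|\le CB/\sqrt N. \tag{6.4}$$

*Step 2: an exactly Gaussian sample.* Write $u=c\bar\zeta+\sqrt{1-c^2}\,w$, where $w$ is a unit vector orthogonal to $\bar\zeta$ and is a function of $\zeta$. Define
$$u'=c'\bar\zeta+\sqrt{1-c'^2}\,w,\qquad z=ROu'.$$
The pairs $(\zeta,Ru')$ and $(\zeta,Ru_0)$ have the same Gram matrix and are independent of $O$. Thus $(O\zeta,z)$ has the same law as $(O\zeta,ROu_0)$.

Given $(O,R)$, the vector $O\zeta$ is standard normal. The vector $ROu_0$ is a function of $(O,R)$, and it is standard normal because $u_0$ is nonrandom. So $O\zeta$ and $z$ are independent standard normal vectors. Given $(\zeta,R,O)$, the matrix $OX_\perp$ has the law of $X_\perp$. By (6.1), $(\tilde X,z)$ has the asserted joint law.

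*Step 3: the remainder.* We have $O^T\Delta=\kappa Ru-r\zeta-\sigma Ru'=\Delta_1\bar\zeta+\Delta_2w$, where
$$\Delta_1=\kappa Rd+r(R-\|\zeta\|)+(\kappa-\sigma)Rc',$$
$$\Delta_2=\kappa R\Big\{\sqrt{1-c^2}-\sqrt{(1-\rho^2)(1-c'^2)}\Big\}.$$
The variable $R$ is independent of $\zeta$, with $ER\le\sqrt N$ and $E\big|R-\|\zeta\|\big|\le\sqrt2$. Moreover, $Ec'^2=1/N$ and $\kappa-\sigma\le r\le\kappa B$. With (6.4), this gives $E|\Delta_1|\le C\kappa B$.

The two radicands in $\Delta_2$ differ by
$$\big|(\rho+c')^2-c^2-2\rho c'-\rho^2c'^2\big|\le3|d|+3\rho|c'|.$$
If $c'^2\le1/2$, the second square root is at least $\sigma/(\sqrt2\kappa)$. The event $c'^2>1/2$ has probability at most $2/N$, and the square roots never differ by more than one. Thus $E|\Delta_2|\le C\kappa^2B/\sigma$, which proves (4.1). ∎

### 6.2. Proof of Theorem 2

*Step 1: the noise level.* Let $\hat J=2\hat a-\mathbb P_2\hat\psi^2$ be the maximum in Step 2 of the procedure, and fix $J\in(0,I(F))$. By (2.2), some finite combination $\psi$ of the $h_k$ has $\int(2\psi'-\psi^2)\,dF>J$. It belongs to $\Psi_L$ for large $n$.

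The function $2\psi'-\psi^2$ is uniformly continuous with compact support. The residuals in $D_2$ are $\varepsilon_i+r_nZ_i$, with independent standard normal $Z_i$, and $r_n=o_P(1)$. Since $D_2$ is a random subset of diverging size, Condition 1 gives $P(\hat J>J)\to1$.

On this event $J/2\le\hat a\le L$. Also $\hat a^2-\hat J\,\mathbb P_2\hat\psi^2=(\hat a-\mathbb P_2\hat\psi^2)^2\ge0$. The choice of sign in $\tilde\psi$ ensures that $L^{-1}\le\hat b^{1/2}\le(\mathbb P_2\hat\psi^2)^{1/2}+L^{-1}$. Hence
$$L^{-2}\le\hat\kappa\le J^{-1/2}+2/(LJ).$$
As $J$ is arbitrary, $\hat\sigma\le\sigma_F+o_P(1)$. Furthermore, $r_n/\hat\kappa\le L^2r_n=o_P(1)$, so $\sigma_n/\hat\sigma\to1$ in probability.

*Step 2: calibration.* For a fixed function $h$ with $|h|\le1$, let $\bar h(t)=E_Zh(t+r_nZ)$ and
$$D(h)=\mathbb P_2h-N^{-1}\sum_{i\in D_3}\bar h(\varepsilon_i).$$
Condition on $\varepsilon$, $D_1$ and $\hat\beta^{\rm ini}$. The difference between $\mathbb P_2h$ and the average of $\bar h(\varepsilon_i)$ over $D_2$ has second moment at most $1/m$. By the variance formula for sampling without replacement, the averages over $D_2$ and over $D_3$ each differ from the average over $D_2\cup D_3$ with second moment at most $1/m$. So
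$$ED(h)^2\le9/m. \tag{6.5}$$

Let $a,b$ be the quantities of Theorem 1 for $D_3$ and $\tilde\psi$, and put $h_0=1$. By (6.5) and a union bound,
$$|\hat a-a|\le L\max_{k\le L}|D(h_k')|=O_P(L^{3/2}m^{-1/2}),$$
$$|\hat b-b|\le4L^2\max_{0\le k,l\le L}|D(h_kh_l)|=O_P(L^3m^{-1/2}).$$
Since $\hat b\ge L^{-2}$, we have $b\ge L^{-2}/2$ with probability tending to one. Together with $|a|\le L$, this yields
$$|\hat\kappa^{-1}-a/\sqrt b|=O_P(L^7m^{-1/2}). \tag{6.6}$$

*Step 3: total variation.* Given $\mathcal G$, the rows in $D_3$ are independent $N(0,\Sigma)$. Theorem 1, with $K=L$, gives
$$E(\|\Delta\|\mid\mathcal G)=O_P\big(L^2r_n+L^7r_n\sqrt{n/m}+n^{-1/2}\big)=o_P(1/L).$$
Given $\mathcal G$ and $(\tilde X,z,\Delta)$, the vector $\tilde y$ is normal with covariance $L^{-2}\mathbf I_N$. Deleting $\Delta$ from its mean changes its law by at most $L\|\Delta\|/2$ in total variation. After this deletion, the law of the sample given $\mathcal G$ is exactly $G_N(\beta^*,\Sigma,\sigma_n)$. This proves the first assertion.

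Finally, let the errors be i.i.d. If $I(F)=\infty$, nothing remains to prove. Otherwise, the residuals in $D_2$ are i.i.d. given $D_1$ and $\hat\beta^{\rm ini}$. Thus (6.6) also holds with $a,b$ replaced by $a_0=E\tilde\psi'(e)$ and $b_0=E\tilde\psi^2(e)$, where the expectation is over a fresh residual $e=\varepsilon_0+r_nZ$. Integration by parts gives
$$a_0=E\psi_f(\varepsilon_0)\tilde\psi(e)\le\sqrt{I(F)b_0}.$$
Hence $\hat\sigma\ge\hat\kappa\ge\sigma_F-o_P(1)$. ∎

### 6.3. Proof of Theorem 3

Suppose that such kernels exist. Fix $r>0$ so small that $H=\frac12\log(1+r^2I(F))\le c/8$. Let $\beta=r\theta$, with $\theta$ uniform on the set $\Theta$ of Lemma 1. Define $\Lambda_\theta$ and $\bar\Lambda$ as in that lemma, with noise level $\sigma_F$. For large $n$, $t=2NH/s\le\frac12\log(p/s)$. So under $G_N(r\theta,\mathbf I_p,\sigma_F)$,
$$E\bar\Lambda\le\exp\{2NH\sqrt{s/p}\}=e^{o(n)}.$$

Fix $\eta\in(0,H/2)$. The event $\bar\Lambda>e^{\eta n}$ has probability at most $e^{-\eta n+o(n)}$ under this law. Under a noise level $\sigma=\sigma_F+o(1)$, the log-likelihood ratio of $\sigma$ against $\sigma_F$ is $o_P(n)$. The same event therefore has probability $o(1)$ under $G_N(r\theta,\mathbf I_p,\sigma)$. Under that law we also have $\log\Lambda_\theta=nH+o_P(n)$, by the law of large numbers.

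From the output of the kernel, form the list
$$\{\theta'\in\Theta:\Lambda_{\theta'}\ge e^{n(H-2\eta)}\bar\Lambda\}.$$
It contains $\theta$ with probability tending to one. By Markov's inequality, it never contains more than a fraction $e^{-n(H-2\eta)}$ of $\Theta$. Fano's inequality for lists and the data processing inequality bound the mutual information in the original sample:
$${\rm MI}(\theta;X,y)\ge(1-o(1))\,n(H-2\eta)-\log2.$$
Comparison with the law under which $y$ is independent of $X$ gives ${\rm MI}(\theta;X,y)\le n\,{\rm MI}(Z;Y)$, where $Y=\varepsilon_1+rZ$. Thus ${\rm MI}(Z;Y)\ge H$.

Stam's inequality states that a density with finite variance and finite Fisher information $J$ has entropy at least $\frac12\log(2\pi e/J)$. Equality holds only for normal densities [Stam (1959), Carlen (1991)]. The conditional density of $Z$ given $Y$ is proportional to $\phi(z)f(Y-rz)$. It is not normal, since $f$ is not. Its Fisher information is
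$$J(Y)=E\big[(Z-r\psi_f(\varepsilon_1))^2\mid Y\big],$$
whose mean is $1+r^2I(F)$. Therefore ${\rm MI}(Z;Y)<\frac12E\log J(Y)\le H$, a contradiction. ∎

### 6.4. Proof of Theorem 4

(a) Let $I$ be the common Fisher information. First consider $N$ observations with error density $f_1$ and a fixed $\beta^{\rm ini}$ with $\|\beta^*-\beta^{\rm ini}\|_\Sigma=r$. Put $e=y-X\beta^{\rm ini}$, and draw $e'$ with independent entries of density $f_2$. Let $O$ be a reflection, or the identity, taking the direction of $\psi_{f_1}(e)$ to that of $\psi_{f_2}(e')$. Output $(OX,\,OX\beta^{\rm ini}+e')$. We claim that its law is within
$$C(r+\sqrt Nr^2) \tag{6.7}$$
in total variation of the model with error density $f_2$.

In (6.1), $OX_\perp$ has the law of $X_\perp$ and is independent of $(O\zeta,e')$. It therefore suffices to study $(O\zeta,e')$. Define densities on $\mathbb R^2$ by
$$p_f(z,t)=\phi(z)f(t-rz),\qquad q_f(z,t)=f(t)\phi(z-r\psi_f(t)).$$
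The input $(\zeta,e)$ has density $p_{f_1}^{\otimes N}$, and the target is $p_{f_2}^{\otimes N}$.

Apply $\|h(\cdot-x)-h+xh'\|_{L_2}\le x^2\|h''\|_{L_2}/2$ to $h=\sqrt f$ and to $h=\sqrt\phi$. For regular $f$, both $\sqrt{p_f}$ and $\sqrt{q_f}$ are then within $Cr^2$ in $L_2(\mathbb R^2)$ of
$$\sqrt{\phi(z)f(t)}\,\{1+rz\psi_f(t)/2\}.$$
Subadditivity of squared Hellinger distance gives ${\rm TV}(p_f^{\otimes N},q_f^{\otimes N})\le C\sqrt Nr^2$.

If $(\zeta,e)$ has density $q_{f_1}^{\otimes N}$, then given $(e,e')$ the vector $O\zeta$ is $N(rO\psi_{f_1}(e),\mathbf I_N)$. The distance from the law of $(O\zeta,e')$ to $q_{f_2}^{\otimes N}$ is thus at most
$$rE\big|\|\psi_{f_1}(e)\|-\|\psi_{f_2}(e')\|\big|\le Cr.$$
The last step holds because each norm differs from $\sqrt{NI}$ by at most $(\int\psi_f^4f/I)^{1/2}$ in expectation. This proves (6.7).

We now use the sample-splitting device of Nussbaum (1996). Divide the sample into halves, compute (4.3) from the first, and transform the second. Proposition 2(a) gives $r^2=o_P(n^{-1/2})$. By (6.7), the pair is within $o(1)$ of two independent samples with error densities $f_1$ and $f_2$. Next compute (4.3) from the transformed second half, and transform the first. The result is within $o(1)$ of $n$ observations with error density $f_2$. Exchanging $f_1$ and $f_2$ gives the other direction.

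(b) Take $\Sigma=\mathbf I_p$, $h=c/2$ and $r^2=h/\sqrt n$. In each experiment, consider the total variation distance between the law at $\beta=0$ and the uniform mixture over $\beta\in r\Theta$. Equivalence would force these two distances to differ by $o(1)$.

For $N(0,2)$ errors, Lemma 1 applies with $t\le nr^2/(2s)\le\frac14\log p$. Since $s^2/p\le p^{-1/3}$, the chi-squared divergence of the mixture from $G_n(0,\mathbf I_p,\sqrt{2+r^2})$ tends to zero. The Fisher information for a normal variance equal to 2 is $1/8$. The distance therefore tends to $2\Phi(h/(4\sqrt2))-1$.

For the Cauchy density $f$, let $\chi=f''/f$. This function and its derivatives are bounded, and $\chi(\tan x)=-\cos2x-\cos4x$. So $\int\chi f=0$ and $\int\chi^2f=1$. Taylor expansion and integration by parts give $E\chi(\varepsilon_1+rZ)=r^2/2+O(r^4)$. Hence $n^{-1/2}\sum_i\chi(y_i)$ tends to $N(0,1)$ at $\beta=0$ and to $N(h/2,1)$ under the mixture. The distance is asymptotically at least $2\Phi(h/4)-1$, which is strictly larger. ∎

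### 6.5. Proof of Theorem 5

(a) By Theorem 2, we may condition on $\mathcal G$ and work under $G_N(\beta^*,\mathbf I_p,\sigma_n)$. Put $\delta=\beta^*-\hat\beta^{\rm ini}$. Then $w\sim N(0,\hat\sigma^2\mathbf I_N)$. Given $w$, the rows of $\tilde X$ are independent $N(w_i\delta/\hat\sigma^2,\ \mathbf I_p-\delta\delta^T/\hat\sigma^2)$.

Thus $T_j$ is conditionally normal, with mean $\beta_j^*$ and standard deviation at most
$$\tau=\hat\sigma^2/\|w\|=(1+o_P(1))\,\hat\sigma/\sqrt n.$$
The probability of a false positive is at most $2p\Phi(-\sqrt{2\log p})\to0$. With probability tending to one,
$$\max_{j\in\mathcal M_*}|T_j-\beta_j^*|\le\tau\{\sqrt{2\log s}+(\log p)^{1/4}\}.$$
Since $\hat\sigma\le\sigma_F+o_P(1)$ and $\sigma>\sigma_F$, every signal is selected with probability tending to one.

(b) Here $I=I(F)<\infty$. Write $\psi=\psi_f$, $\mu=\sigma\omega_n$, $\vartheta=\sigma/\sigma_F\in(0,1)$ and
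$$A=\mu\sqrt{nI/2}=\vartheta(\sqrt{\log p}+\sqrt{\log s}).$$
Then $n\mu^2\asymp\log p=o(n)$. Define $\gamma>0$ by $1-6\gamma=\max\{\vartheta^2,(2\vartheta-1)^2\}$, so that
$$(A-\sqrt{\log s})^2\le(1-6\gamma)\log p. \tag{6.8}$$
Let $f_\mu$ and $\psi_\mu$ be the smoothed density and score of Lemma 2.

*Step 1: counting.* For $|S|=s$, let $P_S$ be the model with $\beta=\mu1_S$, and let $E_S$ be the event that the selector returns $S$. For $|S'|=s-1$, let $Q_{S'}$ be the model with $\beta=\mu1_{S'}$ and error density $f_\mu$. The events $E_S$ are disjoint, so
$$\sum_S\sum_{j\in S}Q_{S\setminus j}(E_S)\le\binom p{s-1}.$$
Hence some $S$ has $\sum_{j\in S}Q_{S\setminus j}(E_S)\le s/(p-s+1)\le2s/p$. Under $P_S$, the likelihood ratio of $Q_{S\setminus j}$ is
$$\Gamma_j=\prod_if_\mu(\varepsilon_i+\mu x_{ij})/f(\varepsilon_i).$$
It follows that
$$P_S(E_S)\le P_S\Big(\max_{j\in S}\Gamma_j<sp^{\gamma-1}\Big)+2p^{-\gamma}. \tag{6.9}$$

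For $x\in\mathbb R^n$, put $V(x)=\sum_i\log\{f_\mu(\varepsilon_i+\mu x_i)/f_\mu(\varepsilon_i)\}$. By Lemma 2, $\prod_i(f/f_\mu)(\varepsilon_i)$ has mean $e^{o(\log p)}$. Markov's inequality gives $\log\Gamma_j\ge V(X_j)-o_P(\log p)$, with the same remainder for all $j$.

*Step 2: a typical column.* Let $\xi\sim N(0,\mathbf I_n)$ be independent of $\varepsilon$. The summands of $V(\xi)$ are independent copies of
$$V_1=-\mu Z\int_0^1\psi_\mu(\varepsilon_1+\mu vZ)\,dv.$$
For bounded $h$, Stein's identity applied to $f$ gives $EZh(\varepsilon_1+tZ)=tE\psi(\varepsilon_1)h(\varepsilon_1+tZ)$. Therefore
$$EV_1=-\mu^2\int_0^1v\,E\psi(\varepsilon_1)\psi_\mu(\varepsilon_1+\mu vZ)\,dv.$$
The measure $\int_0^1v\,\mathcal L(vZ)\,dv$ has density at most $\phi$, which is at most a constant times the Laplace density. By Lemma 2, $EV_1=-\mu^2I/2+o(\mu^2)$. Jensen's inequality and Stein's identity also give
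$$EV_1^2\le\mu^2E\Big[Z\int_0^Z\psi_\mu^2(\varepsilon_1+\mu x)\,dx\Big]=\mu^2E\psi_\mu^2(\varepsilon_1+\mu Z)\le C\mu^2.$$
Thus $V(\xi)=-A^2+o_P(\log p)$.

*Step 3: the most favorable column.* Choose a bounded $\bar\psi$ with
$$\int\psi\bar\psi\,dF\ge(1-\gamma)\Big(I\int\bar\psi^2\,dF\Big)^{1/2}>0.$$
Let $u$ be the direction of $-\bar\psi(\varepsilon)$, and let $j^*$ maximize $u^TX_j$ over $j\in S$. This choice does not depend on the components of the columns orthogonal to $u$. We may therefore write $X_{j^*}=\xi+\tau u$, with $\xi$ as in Step 2 and $\tau=\sqrt{2\log s}+O_P(1)$. Now
$$V(X_{j^*})-V(\xi)=-\mu\int_0^\tau\sum_iu_i\,\psi_\mu\big(\varepsilon_i+\mu(\xi_i+tu_i)\big)\,dt.$$

With probability tending to one, $|\tau|\le2\sqrt{\log p}$ and $\|u\|_\infty\le C/\sqrt n$. The latter event depends only on $\varepsilon$. On it, for large $n$, we have $|tu_i|\le1$ whenever $|t|\le2\sqrt{\log p}$. The conditional density of $\xi_i+tu_i$ is then at most a constant times the Laplace density.

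By Lemma 2, replacing the $i$th score in the integral by $\psi(\varepsilon_i)$ causes an error of $o_P(\mu\sqrt{n\log p})=o_P(\log p)$. The law of large numbers then gives
$$V(X_{j^*})-V(\xi)\ge2(1-\gamma)A\sqrt{\log s}-o_P(\log p).$$
Combining the steps with (6.8) and $A\sqrt{\log s}\le2\log p$, we obtain
$$\begin{aligned}\log\Gamma_{j^*}&\ge\log s-(A-\sqrt{\log s})^2-4\gamma\log p-o_P(\log p)\\&\ge\log s-(1-2\gamma)\log p-o_P(\log p).\end{aligned}$$
So the right side of (6.9) tends to zero. ∎

### 6.6. Proof of Theorem 6

By Theorem 2, we may condition on $\mathcal G$ and work in the Gaussian model with noise level $\sigma_n\le\hat\sigma$. The contraction argument below follows Zhang (2013). Let $\beta^o$ be the least squares estimator on $\mathcal M_*$. Put $q=\tilde X^T(\tilde y-\tilde X\beta^o)/N$, which vanishes on $\mathcal M_*$.

Theorem 1 of Raskutti, Wainwright and Yu (2010) states that, when $\max_j\Sigma_{jj}\le1$, with probability at least $1-Ce^{-N/C}$,
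$$\|\tilde Xv\|/\sqrt N\ge\|v\|_\Sigma/4-9\sqrt{(\log p)/N}\,\|v\|_1\quad\text{for all }v.$$
Hence, with probability tending to one,
$$\|\tilde Xv\|^2/N\ge c_0\|v\|^2/64\quad\text{whenever }\|v\|_1\le4\sqrt s\|v\|, \tag{6.10}$$
and every column has squared norm at most $2N$.

Given such a design, $q_j$ and $\beta_j^o-\beta_j^*$ are centered normal, with variances at most $2\hat\sigma^2/N$ and $64\hat\sigma^2/(c_0N)$. A union bound gives $\|q\|_\infty\le\lambda_*/2$ and $\|\beta^o-\beta^*\|_\infty\le t_*$ with probability tending to one. With $C_3=2304$, the signals are at least $3t_*$ with probability tending to one. Then $\beta^o$ has the correct signs, and $|\beta_j^o|\ge2t_*$ on $\mathcal M_*$.

Work on these events. Let $B_k$ be the set of wrongly weighted indices at stage $k$: signals with $d_j^{(k)}=1$ and noise variables with $d_j^{(k)}=0$. Then $|B_1|=s$. For $v=\beta^{(k)}-\beta^o$, the Karush–Kuhn–Tucker conditions give
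$$\|\tilde Xv\|^2/N\le\lambda_*\|v_{B_k}\|_1-\tfrac12\lambda_*\|v_{\mathcal M_*^c\setminus B_k}\|_1.$$
If $|B_k|\le s$, this implies $\|v\|_1\le\|v_{\mathcal M_*}\|_1+3\|v_{B_k}\|_1\le4\sqrt s\|v\|$. By (6.10), $\|v\|\le t_*|B_k|^{1/2}/2$. Each $j\in B_{k+1}$ has $|v_j|\ge t_*$, so $|B_{k+1}|\le|B_k|/4$. At the last stage $B_k$ is empty and $\hat\beta=\beta^o$. This proves (1).

For $\beta^o$, the vector $\sigma_n^{-1}(\tilde S^T\tilde S)^{1/2}(\beta_1^o-\beta_1^*)$ is exactly $N(0,\mathbf I_s)$. It is independent of the residual variance, which is $\sigma_n^2(1+O_P(N^{-1/2}))$. Since ${\rm TV}(N(0,x\mathbf I_s),N(0,\mathbf I_s))\le C\sqrt s\,|x-1|$ and $s/N\to0$, assertion (2) follows.

Given the design, the variable in (3), computed from $\beta^o$, is centered normal. By the Wishart identity, its variance is distributed as $n\sigma_n^2/\chi^2_{N-s+1}$. This tends to $1/I(F)$ in probability, which proves (3). ∎

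### 6.7. Proof of Proposition 1

Suppose that the distance tends to zero along a subsequence, and let $\tilde y$ be the output of the kernel. Define
$$b(t)=\operatorname{sgn}(t)1\{|t|>2\sigma^2\},\qquad \alpha=P(|Z|>2\sigma),\qquad \gamma=EZb(\sigma Z)/\sigma\ge2\alpha.$$
Fix $h\in(0,\alpha)$, and let $\Gamma_j$ be the Cauchy likelihood ratio of $\beta=h1_{\{j\}}/\sqrt n$ against $\beta=0$. The Cauchy score $\psi(t)=2t/(1+t^2)$ satisfies $|\psi|\le1$. Put $U_j=X_j^T\psi(y)/\sqrt n$ and $V_j=X_j^Tb(\tilde y)/\sqrt n$. Let $\bar E$ denote expectation under $\beta=0$, averaged over $j$.

We have $\bar E\Gamma_j^2=(1+h^2/(2n))^n$, $\bar E\Gamma_jU_j\to h/2$ and $\bar EU_j^2=1/2$. Hence
$$\bar E(\Gamma_j-1-hU_j)^2\to e^{h^2/2}-1-h^2/2\le h^4.$$
Orthogonality of $X/\sqrt n$ gives $n^{-1}\sum_jV_j^2\le1$ and
$$\bar EV_jU_j=n^{-1}E\,b(\tilde y)^T\psi(y)\le n^{-1}E\|b(\tilde y)\|_1\to\alpha.$$
Let $\pi_M$ denote clipping to $[-M,M]$. The Cauchy–Schwarz inequality yields
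$$\bar E\pi_M(V_j)(\Gamma_j-1)\le h\alpha+h\{\bar E(V_j-\pi_M(V_j))^2\}^{1/2}+h^2+o(1). \tag{6.11}$$

In the Gaussian model, the law of $V_j$ does not depend on $j$. It tends to $N(0,\alpha)$ under $\beta=0$, with bounded fourth moments, and to $N(h\gamma,\alpha)$ under the $j$th alternative. Both $\pi_M(V_j)$ and $n^{-1}\sum_j(V_j-\pi_M(V_j))^2$ are bounded functions of $\tilde y$, so their limiting expectations are the Gaussian ones. Letting $n\to\infty$ and then $M\to\infty$ in (6.11) gives $h\gamma\le h\alpha+h^2$. This contradicts $\gamma\ge2\alpha$ and $h<\alpha$. ∎

### 6.8. Proof of Proposition 2

(a) Condition on $\varepsilon$ and the index set $D_1$. Let
$$H(\delta)=m^{-1}\sum_{i\in D_1}\{\ell(\varepsilon_i+x_i^T\delta)-\ell(\varepsilon_i)\}.$$
For $0\le t\le1$, Taylor's formula gives
$$E\ell(e+tZ)-\ell(e)\ge\tfrac12t^2\ell''(|e|+1)\,EZ^21\{|Z|\le1\}.$$
Since $\ell''>0$ and $F\ne0$, there is a constant $c_F>0$ such that, with probability tending to one, $EH(\delta)\ge c_F\|\delta\|_\Sigma^2$ whenever $\|\delta\|_\Sigma\le1$.

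Put $t=4\lambda\sqrt{s/c_0}/c_F$, which tends to zero, and let
$$\mathcal T=\{\delta:\|\delta\|_\Sigma\le t,\ \|\delta\|_1\le4t\sqrt{s/c_0}\}.$$
Let $W\sim N(0,\Sigma)$, and let $\|W\|_{(s)}$ be the Euclidean norm of its $s$ largest entries in absolute value. For $\delta\in\mathcal T$,
$$|W^T\delta|\le\|W\|_{(s)}(\|\delta\|+\|\delta\|_1/\sqrt s)\le5t\|W\|_{(s)}/\sqrt{c_0}.$$
Taking $x=4\log(ep/s)$ in $\|W\|_{(s)}^2\le sx+\sum_j(W_j^2-x)_+$ shows that $E\|W\|_{(s)}^2\le Cs\log(ep/s)$.

Symmetrization and contraction [Bühlmann and van de Geer (2011), Theorems 14.3 and 14.4] bound $E\sup_{\mathcal T}|H-EH|$ by $4m^{-1/2}E\sup_{\mathcal T}|W^T\delta|$. By the Poincaré inequality, $\sup_{\mathcal T}|H-EH|$ has variance at most $t^2/m$. Since $s\log(ep/s)\to\infty$, a sufficiently large $C_1$ ensures that, with probability tending to one,
$$\sup_{\mathcal T}|H-EH|\le\eta:=\lambda t\sqrt{s/c_0}.$$
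On $\mathcal T$, the objective in (4.3) at $\beta^*-\delta$ then exceeds its value at $\beta^*$ by at least
$$c_F\|\delta\|_\Sigma^2+\lambda\|\delta\|_1-3\eta.$$
On the boundary of $\mathcal T$, one of the first two terms equals $4\eta$. By convexity, every minimizer has $\delta\in\mathcal T$.

(b) Draw two disjoint random subsets of $D_1$ of size $k$. Use $\beta^{\rm ini}=0$ and $\psi=4+\arctan$. Compute $\hat\kappa$ from the first subset as in (2.4). Apply (2.3) to the second, add $N(0,\mathbf I_k)$ noise, and run $\mathcal A$.

Here $r=\|\beta^*\|_\Sigma$ is bounded and $4\le b\le36$. Stein's identity gives $ra\le\pi/2$. By Condition 1, $a$ is bounded away from zero with probability tending to one. The argument for (6.5) gives $\hat\kappa^{-1}=a/\sqrt b+O_P(k^{-1/2})$. So, with probability tending to one, $\hat\kappa$ is bounded and $r/\hat\kappa\le0.9$. Theorem 1 now yields $\|\Delta\|=O_P(1)$.

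By the Cauchy–Schwarz inequality, shifting a standard normal vector by $\Delta$ raises the probability of an event from $x$ to at most $e^{\|\Delta\|^2/2}\sqrt x$. For every fixed $M$, the failure probability of $\mathcal A$ is therefore at most $P(\|\Delta\|>M)+e^{M^2/2}o(1)$. Let $n\to\infty$ and then $M\to\infty$. ∎

### 6.9. Lemmas

The first lemma is a standard second-moment computation; compare Reeves, Xu and Zadik (2019).

**Lemma 1.** *Let $\Theta=\{s^{-1/2}1_S:|S|=s\}$. Let $\Lambda_\theta$ be the density of $G_N(r\theta,\mathbf I_p,\sigma)$ with respect to $Q=G_N(0,\mathbf I_p,\sqrt{\sigma^2+r^2})$, and let $\bar\Lambda$ be its average over $\Theta$. With $t=(N/s)\log(1+r^2/\sigma^2)$, for every $\theta\in\Theta$,*
$$E_Q\Lambda_\theta\bar\Lambda=E_Q\bar\Lambda^2\le\exp(s^2te^t/p).$$

*Proof.* The equality follows by symmetry. Let $\rho^2=r^2/(\sigma^2+r^2)$. By Mehler's formula, the likelihood ratio of one observation is
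$$\sum_k\rho^k{\rm He}_k(x^T\theta)\,{\rm He}_k\big(y/\sqrt{\sigma^2+r^2}\big),$$
where ${\rm He}_k$ are the orthonormal Hermite polynomials. Hence
$$E_Q\Lambda_\theta\Lambda_{\theta'}=(1-\rho^2\theta^T\theta')^{-N}\le e^{t|S\cap S'|},$$
where the inequality uses convexity of $x\mapsto-\log(1-\rho^2x)$ on $[0,1]$. For uniform $S'$, the overlap is hypergeometric. Its moment generating function is at most the binomial one [Hoeffding (1963)], and $\{1+(s/p)(e^t-1)\}^s\le\exp(s^2te^t/p)$. ∎

**Lemma 2.** *Let $\varepsilon_1$ have density $f$, score $\psi$ and finite Fisher information $I$. Let $U$ be an independent standard Laplace variable. Let $f_\mu$ be the density of $Y=\varepsilon_1+\mu U$, and put $\psi_\mu=-f_\mu'/f_\mu$. Then $|\psi_\mu|\le1/\mu$ and, as $\mu\to0$,*
$$E\{\psi_\mu(Y)-\psi(\varepsilon_1)\}^2\to0,\qquad \int f^2/f_\mu=1+o(\mu^2).$$

*Proof.* The kernel $k(x)=e^{-|x|/\mu}/(2\mu)$ satisfies $k'=-\operatorname{sgn}(x)k/\mu$, and $k-\mu^2k''$ is the point mass at zero. Using $f_\mu'=f'*k=f*k'$ and $f-f_\mu=-\mu^2f'*k'$, we obtain
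$$\psi_\mu(Y)=E[\psi(\varepsilon_1)\mid Y]=\mu^{-1}E[\operatorname{sgn}U\mid Y],$$
$$(f/f_\mu)(Y)-1=-\mu E[\psi(\varepsilon_1)\operatorname{sgn}U\mid Y].$$
The bound on $\psi_\mu$ follows.

For bounded continuous $h$, we have $\|\psi(\varepsilon_1)-h(Y)\|_{L_2}\to\|\psi-h\|_{L_2(F)}$, and this limit can be made arbitrarily small. Since conditional expectation is an $L_2$ projection, the first limit holds. Also,
$$\big\|E[\psi(\varepsilon_1)\operatorname{sgn}U\mid Y]\big\|_{L_2}\le\|\psi(\varepsilon_1)-h(Y)\|_{L_2}+\|h\|_\infty\,\mu\sqrt I.$$
The left side therefore tends to zero. Since $\int f^2/f_\mu-1=E\{(f/f_\mu)(Y)-1\}^2$, the second assertion follows. ∎
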